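# Monodromy of Exponential Sums in Large Characteristic

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** A family of exponential sums defined over a finitely generated subring of $\mathbb C$ has a geometric monodromy group at each prime. The analogous family of exponential integrals satisfies a differential equation, with a Galois group $G$. We prove that this equation determines the monodromy groups at almost all primes, for any number of parameters and without any purity hypothesis. They are obtained from $G$ by replacing a torus with an explicit group of $p$-torsion points. In particular, they coincide with $G$ when $G^\circ$ is semisimple.

## 0. Introduction

Let $R\subset\mathbb C$ be a finitely generated ring, $S$ a smooth $R$-scheme with geometrically connected fibres of dimension $d$, $\pi\colon X\to S$ a morphism, and $f$ a regular function on $X$. (All schemes are separated and of finite type.) These data define a family of sums and a family of integrals,
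$$s\mapsto\sum_{x\in X_s(k)}\psi(f(x)),\qquad s\mapsto\int_{\gamma_s}e^f\eta .$$
The sums depend on a **finite place** $v$, by which we mean a homomorphism from $R$ to a finite field $k$, of characteristic $p$, together with a non-trivial additive character $\psi$ of $k$.

Each family has a group. Fix a prime $\ell$ invertible in $R$, an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, an integer $i$, and a mixed $\ell$-adic complex $\mathcal K$ on $X$. The constant sheaf gives the families above, and Kummer sheaves insert multiplicative characters. Let $G_v$ be the geometric monodromy group of
$$\mathcal F_v=R^i\pi_!(\mathcal K\otimes\mathcal L_\psi(f))$$
on a dense open subset of $S_{\bar k}$. Let $G$ be the differential Galois group of the integrable connection
$$\mathcal F_\infty=R^i\pi_!(\mathcal K\otimes e^f)$$
over $\mathbb C(S)$, where the same operations are now performed on $D$-modules. For smooth $\pi$ and constant $\mathcal K$, this is the dual of an exponentially twisted Gauss–Manin connection. By Deligne [3], the groups $G_v$ control the distribution of the sums. How do they vary with $v$, and what have they to do with $G$?

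The expectation that $G$ governs $G_v$ for all large $p$ is due to Katz [8], who discussed it for one-parameter families. When $f=0$, it follows from the specialization theory of the tame fundamental group. Katz proved a comparison theorem for Fourier transforms on the affine line, where the parameter enters the phase as a linear factor [9, Chap. 14]. Xu and Zhu [19] compared the two groups for Kloosterman sheaves of reductive groups by $p$-adic methods. For general families, the uniformity theorems of [11] and [18] bound ranks and Betti numbers independently of $p$, but do not identify the groups. We know of no earlier proof, in this generality, even that $G_v^\circ$ is eventually independent of $v$.

This paper answers the question for all families as above. Say that a statement holds for **almost all** $v$ if it holds whenever some fixed non-zero element of $R$ has non-zero image in $k$. For $R=\mathbb Z[1/\ell]$, this means for all $k$ and $\psi$ once $p$ is large. Write $G^+$ for the subgroup of $G$ generated by its unipotent elements. We show that for almost all $v$, after conjugation,
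$$G_v\subset G,\qquad G_v^\circ=G^+,\qquad G_vG^\circ=G .$$
Thus $G_v=G$ if $G^\circ$ is semisimple. In general $G^\circ/G^+$ is a torus, and Theorem 4.3 identifies the finite group $G_v/G^+$ exactly.

The torus makes a real difference. For the sums $\sum_{x^m=s}\psi(x)$ one finds
$$G=(\mathbb C^\times)^{\varphi(m)}\rtimes\mathbb Z/m\mathbb Z,\qquad G_v=(\mathbb Z/p\mathbb Z)^e\rtimes\mathbb Z/m\mathbb Z,$$
where $e$ is the order of $p$ modulo $m$.

The guiding idea comes from Larsen's study of isolated Sato–Tate measures [13]: finitely many spaces of invariants distinguish a compact group from all of its proper subgroups, unless a central torus can be approximated by torsion. We prove that $G_v$ and $G$ have the same invariants in any one tensor space, outside a set of bad places that depends on the space. Rigidity then reduces these infinitely many conditions to one.

The invariants are compared in a category of perverse sheaves under additive convolution. Over $\mathbb C$ this category is due to Katz [9, Chap. 12], and it underlies [12] and [5]. Our use of it over a function field, with a theorem of the fixed part, is modelled on arguments for abelian varieties in [14] and [7].

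Section 1 extends Larsen's finiteness statement to groups that need not be reductive. Section 2 constructs the convolution category, and Section 3 compares invariants. Section 4 analyses the torus and proves the main theorem. Section 5 treats finite monodromy and equidistribution as $p\to\infty$.

## 1. Detecting subgroups by invariants

All groups in this section are complex linear algebraic groups, subgroups are closed, and reductive groups may be disconnected. We write $N_u$ for the unipotent radical of $N$. Then $N^+$ is the inverse image of the derived group of $N^\circ/N_u$, and $N^\circ/N^+$ is the largest torus quotient of $N^\circ$. We call $N$ **toral** if $N^\circ$ is a torus.

The first lemma is a form of [13, Theorem 1.3]. We include a direct proof.

**Lemma 1.1:** *If $L^\circ$ is semisimple, there is a representation $W$ of $L$ such that $W^H\ne W^L$ for every proper reductive subgroup $H$.*

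*Proof:* By Jordan's theorem, there is an integer $J$ such that every finite linear group of degree at most $\dim L$ has an abelian subgroup of index at most $J$. The irreducible representations of such a group have dimension at most $J$. Put
$$W=\mathbb C[L/L^\circ]\oplus\operatorname{End}(\mathfrak l)\oplus\operatorname{End}(\mathfrak l^{\otimes J}),$$
and let $H$ be reductive with $W^H=W^L$.

The first summand shows that $H$ meets every component of $L$. Every $H$-submodule of $\mathfrak l$ or $\mathfrak l^{\otimes J}$ is the image of an $H$-equivariant projector, so it is $L$-stable. In particular $\mathfrak h$ is an $L$-stable ideal, and $H$ acts on $\mathfrak s=\mathfrak l/\mathfrak h$ through a finite group. Hence $\mathfrak s^{\otimes J}$ is a sum of $L$-modules of dimension at most $J$.

If $\mathfrak s\neq0$, it contains a copy of $\mathfrak{sl}_2$, which has an irreducible submodule of dimension $2J+1$ in $\mathfrak s^{\otimes J}$. This is impossible, so $H=L$. ∎

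**Proposition 1.2:** *Every group $N$ has a representation $W$ with the following property. If $H\subset N$ has reductive image in $N/N_u$ and $W^H=W^N$, then $H\supset N^+$ and $HN^\circ=N$. If moreover $H$ and $N$ have the same invariants in every representation of $N$, then $H=N$.*

*Proof:* Let $L=N/N_u$, let $Z$ be the connected centre of $L^\circ$, and let $W_1$ be given by Lemma 1.1 for $L/Z$. Put $Y=N_u/[N_u,N_u]$. A Levi decomposition identifies $N/[N_u,N_u]$ with $Y\rtimes L$, which acts on $Y$ by affine transformations. Let $\mathrm{Aff}(Y)$ be the resulting representation on affine functions, and let $Y^*$ be the dual of the linear $L$-module $Y$. We take
$$W=W_1\oplus\operatorname{Hom}(Y^*,\mathrm{Aff}(Y)).$$

By the choice of $W_1$, the group $H$ maps onto $L/Z$. Its image in $L$ therefore meets every component and contains the derived group of $L^\circ$.

Let $Y_0\subset Y$ be the image of $H\cap N_u$. Then $H$ acts on the affine space $Y/Y_0$ through its reductive image in $L$, so it has a fixed point. The affine functions vanishing there form an $H$-submodule of $\mathrm{Aff}(Y)$ isomorphic to $(Y/Y_0)^*$, which is a direct summand of the $H$-module $Y^*$. If $Y_0\ne Y$, we obtain an $H$-map $Y^*\to\mathrm{Aff}(Y)$ whose image contains a non-constant function. It cannot be an $N$-map, because $N_u$ acts trivially on $Y^*$ and transitively on $Y$. Thus $Y_0=Y$. As $N_u$ is nilpotent, $H\supset N_u$, and the first assertion follows.

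For the second, divide by $N^+$. Then $H$ is reductive, so $N/H$ is affine. Every regular function on it is constant, so it is a point. ∎

## 2. A common source for sums and integrals

We may localize $R$, and we assume that it is regular. Adjoin to the finite places a place $\infty$. For an $R$-scheme $Y$, write $Y_v$ for $Y_{\bar k}$ if $v$ is finite and for $Y_{\mathbb C}$ if $v=\infty$.

A complex on $Y$, or on $Y_v$ for finite $v$, is a bounded constructible $\overline{\mathbb Q}_\ell$-complex. A complex on $Y_\infty$ is a bounded holonomic complex of algebraic $D$-modules. A complex $A$ on $Y$ gives a complex $A_v$ on $Y_v$ by pull-back, followed at $\infty$ by comparison with the complex topology [1, §6.1] and the Riemann–Hilbert correspondence. We normalize the operations on $D$-modules to match those on sheaves, with connections in degree zero. Then $A\mapsto A_v$ commutes at every place with tensor product, pull-back, and direct image with compact supports. All of these functors are derived.

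Let $\mathcal T_v$ be the tensor category of lisse sheaves (at $\infty$, of integrable connections) on variable dense open subsets of $S_v$. Let $E_v$ denote $\mathcal L_\psi$ or the connection $e^x$ on the affine line.

For $U\subset S$ open and dense, let $q\colon\mathbb A^1_U\to U$ be the projection. For complexes on $\mathbb A^1_U$ define
$$A*A'=\mathrm{sum}_!(A\boxtimes_U A'),\qquad \Phi_v(A)=q_!(A_v\otimes E_v).$$
Convolution is a symmetric monoidal structure with unit $\delta_0$, where $\delta_h$ denotes the constant sheaf on the graph of $h$. Since $\mathrm{sum}^*E_v=E_v\boxtimes E_v$, the Künneth formula makes $\Phi_v$ a tensor functor. It commutes with pull-back and with compactly supported direct image in the base. It kills complexes pulled back from $U$, because $E_v$ has no compactly supported cohomology.

Let $\mathcal D$ be the limit of these categories as $U$ shrinks. Any finite diagram in $\mathcal D$ is defined over some $U$, so $\Phi_v$ can be applied to it at $\infty$ and at almost all finite places. If $F$ is the function field of $S$, then $\mathcal D$ is the category of horizontal complexes on $\mathbb A^1_F$ of Huber [6] and Morel [17]. We use the following facts from those papers, which rest on [3].

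* Horizontal complexes have the six operations and a perverse t-structure, compatible with the conservative functor of restriction to the geometric generic fibre.
* Perverse objects have finite length. A simple one is represented by an irreducible lisse sheaf $\mathcal V$ on a closed subscheme $Z\subset\mathbb A^1_U$ finite étale over $U$, or by $j_*\mathcal V[1]$ with $\mathcal V$ irreducible and lisse on the complement of such a $Z$.
* Mixedness is preserved by the six operations, by perverse cohomology, and by perverse subquotients. For a simple mixed object, $\mathcal V$ may be taken pure.

We also use the basic properties of the Fourier transform of a regular $D$-module ([15]; [9, Chaps. 2, 12]).

**(F)** If $A$ is a perverse sheaf on $\mathbb A^1_{\mathbb C}$, the Fourier transform of its $D$-module restricts on $\mathbb G_m$ to a connection $\widehat A$. This is regular at $0$, and its exponential factors at infinity have the form $e^{ct}$. Its rank is the total dimension of the vanishing cycles of $A$. Its fibre at $t=1$, placed in degree zero, is $\Phi_\infty(A)$.

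**Lemma 2.1:** *Let $A\in\mathcal D$ be perverse. For $U$ small enough and every place $v$ with $U_v\neq\emptyset$, the stalks of $\Phi_v(A)$ are concentrated in degree zero. If $A$ is simple and mixed, $\Phi_v(A)$ is a semisimple object of $\mathcal T_v$.*

*Proof:* Shrink $U$ so that $A$ is perverse on every geometric fibre and its cohomology sheaves are lisse off a subscheme $Z$ finite étale over $U$. At $\infty$, the first assertion follows from (F).

Since $U$ has generic characteristic zero, Abhyankar's lemma shows that these sheaves are tame along $Z$ and at infinity on every fibre, and that $j_*$ commutes with passage to fibres. At a finite place, their tensor products with $\mathcal L_\psi$ are therefore totally wild at infinity. A perverse sheaf on the affine line has compactly supported cohomology only in degrees $0$ and $1$. The group in degree $1$ is the space of coinvariants of the generic stalk, and here it vanishes.

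Now let $A$ be simple and mixed, and let $v$ be finite. If $A$ is supported on $Z$, then $\Phi_v(A)$, viewed over $k$, is visibly pure. Otherwise total wildness identifies its stalk at a closed point with $H^1$ of $\mathbb P^1$ with coefficients in the middle extension of $\mathcal V\otimes\mathcal L_\psi$. This is pure by [3, 3.2.3]. A pure lisse sheaf on a normal variety is geometrically semisimple [3, 3.4.1].

At $\infty$, the local system $\mathcal V$ is semisimple, because the geometric fundamental group is normal in the arithmetic one. So $A_\infty\otimes E_\infty$ is, up to shift, a semisimple holonomic module. It is purely irregular along infinity. Over a dense open subset of $U_{\mathbb C}$, its $!$- and $*$-extensions to the relative projective line therefore agree, and this extension is semisimple. We conclude by Mochizuki's theorem [16]: the direct image of a semisimple holonomic module under a projective morphism has semisimple cohomology modules. ∎

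Let $\mathcal D_0\subset\mathcal D$ consist of the $A$ with $q_!A=0$, and let $\mathcal P$ consist of the perverse objects of $\mathcal D_0$. The cycle class of the zero section gives a triangle
$$\mathbf 1\to\delta_0\to q^!\overline{\mathbb Q}_\ell\to$$
with $\mathbf 1\in\mathcal D_0$. Put $\Pi(A)=A*\mathbf 1$. It lies in $\mathcal D_0$ by the Künneth formula, and the cone of $\Pi(A)\to A$ is $q^!q_!A$. Thus $\mathbf 1$ is a unit for $\mathcal D_0$, the functor $\Pi\colon\mathcal D\to\mathcal D_0$ is a tensor functor, and $\Phi_v\Pi=\Phi_v$.

**Lemma 2.2:** *Under convolution, $\mathcal P$ is a neutral Tannakian category over $\overline{\mathbb Q}_\ell=\mathbb C$, and $\Pi$ is an exact functor from perverse objects to $\mathcal P$.*

*Proof:* As $q_!$ of a perverse object lives in two adjacent degrees, the spectral sequence computing $q_!A$ from the perverse cohomology of $A$ degenerates. So $\mathcal D_0$ is stable under perverse truncation, and $\mathcal P$ is its heart.

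Choose an embedding $s\colon F\to\mathbb C$ over $R$, and let $\omega_s(A)=\Phi_\infty(A_s)$. By (F), this tensor functor is t-exact. The only perverse objects it kills are the geometrically constant ones, and no non-zero such object lies in $\mathcal P$. Hence $\omega_s$ is exact and faithful on $\mathcal P$, and an object of $\mathcal D_0$ lies in $\mathcal P$ exactly when its image is concentrated in degree zero. It follows that $\mathcal P$ contains $\mathbf 1$ and is stable under convolution, that $\operatorname{End}(\mathbf 1)=\mathbb C$, and that $\Pi$ is t-exact.

By [4, Proposition 1.20], such a category is rigid provided that every $P$ with $\dim\omega_s(P)=1$ is invertible. Let $P'$ be the relative Verdier dual of $[-1]^*P$. By (F), $\omega_s(P')$ is also a line. Base change and adjunction give
$$\operatorname{Hom}(A*P,\delta_0)=\operatorname{Hom}(q_!(A\otimes[-1]^*P),\overline{\mathbb Q}_\ell)=\operatorname{Hom}(A,P').$$
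The non-zero map $\Pi(P')\to P'$ thus gives a non-zero map $\Pi(P')*P\to\delta_0$. It lifts to $\mathbf 1$, since objects of $\mathcal D_0$ have no non-zero maps to $q^!\overline{\mathbb Q}_\ell$. A non-zero map between objects of dimension one is an isomorphism. ∎

By Lemma 2.1, $\Phi_\infty\colon\mathcal P\to\mathcal T_\infty$ is an exact tensor functor, hence faithful. Any given exact sequence or duality in $\mathcal P$ is also preserved by $\Phi_v$ for almost all finite $v$. In particular, $\Phi_v(P)$ has rank $\dim P$ for almost all $v$.

Call an object of $\mathcal P$ **admissible** if it has the form $\Pi(A)$ with $A$ perverse and mixed. The example that concerns us is
$$M=\Pi\bigl({}^pH^i((\pi,f)_!\mathcal K)\bigr).\tag{$*$}$$
Apply Lemma 2.1 to all the perverse cohomology objects of $(\pi,f)_!\mathcal K$. The projection formula then gives $\Phi_v(M)=\mathcal F_v$ in $\mathcal T_v$, both for $v=\infty$ and for almost all finite $v$.

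## 3. Comparing invariants

The preceding section applies also with $\operatorname{Spec}R$ in place of $S$, and gives a category $\mathcal P_R$. An object of $\mathcal P$ is **constant** if it is isomorphic to the pull-back of an object of $\mathcal P_R$. The functors $\Phi_v$ take constant objects to trivial ones.

**Proposition 3.1:** *Every $P\in\mathcal P$ has a constant quotient $P_0$ such that, for $v=\infty$ and for almost all finite $v$, $\Phi_v(P_0)$ is the largest trivial quotient of $\Phi_v(P)$ in $\mathcal T_v$.*

*Proof:* Choose $U$ as in Lemma 2.1. Write $\sigma$ for $U\to\operatorname{Spec}R$ and for its base changes. As $\sigma$ is smooth, $\sigma_\sharp=\sigma_!(d)[2d]$ is left adjoint to $\sigma^*$. The functors $\Phi_v$ respect this adjunction, by the compatibility of the trace map with base change and the projection formula.

The objects $C^j={}^pH^j(\sigma_\sharp P)$ belong to $\mathcal P_R$, and only finitely many are non-zero. Applying Lemma 2.1 to each of them, we get
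$$\Phi_v(C^j)=H_c^{2d+j}(U_v,\Phi_v(P))(d)\tag{3.1.1}$$
for $v=\infty$ and almost all finite $v$.

The complex $\Phi_v(P)$ is lisse, in degree zero, on each stratum of some stratification of $U_v$. By excision and Poincaré duality on the open stratum, the right side of (3.1.1) vanishes for $j>0$. For $j=0$ it is the largest trivial quotient of $\Phi_v(P)$ in $\mathcal T_v$, and the quotient map is induced by the unit of adjunction.

Taking $v=\infty$ shows that $C^j=0$ for $j>0$. We can therefore form the composite
$$P\to\sigma^*\sigma_\sharp P\to\sigma^*C^0=P_0 .$$
At each place under consideration, $\Phi_v$ carries it to the quotient map just described. It is an epimorphism because $\Phi_\infty$ is exact and faithful. ∎

Let $M$ be any admissible object and $\langle M\rangle$ the Tannakian subcategory it generates. Compose $\Phi_\infty$ with the fibre at a point where $\Phi_\infty(M)$ is lisse. This gives a fibre functor $\omega$ on $\langle M\rangle$, with Tannaka group $\Gamma\subset\mathrm{GL}(V)$, where $V=\omega(M)$. The differential Galois group $G$ of $\Phi_\infty(M)$ is a subgroup of $\Gamma$. For finite $v$, let $\omega_v(P)$ be the geometric generic stalk of $\Phi_v(P)$, and let $G_v$ be the monodromy group of $\Phi_v(M)$.

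No single $\omega_v$ has been defined on all of $\langle M\rangle$, so we pass to a limit. Call a sequence of finite places $v_n$ **generic** if each non-zero element of $R$ vanishes at only finitely many of them. Since $R$ is countable, a statement which does not hold for almost all $v$ fails at every term of some generic sequence.

Fix a generic sequence and a non-principal ultrafilter, and say "most $n$" for a set of indices in the ultrafilter. The ultraproduct of the $\omega_{v_n}$ is a fibre functor on $\langle M\rangle$ over the ultrapower $\Omega$ of $\mathbb C$. Since $\Omega$ is algebraically closed, this functor is isomorphic to $\omega\otimes\Omega$ [4, Theorem 3.2]. Choose an isomorphism $\alpha$. For each $P$ it is represented by isomorphisms
$$\alpha_{P,n}\colon\omega(P)\to\omega_{v_n}(P),$$
and each compatibility with a morphism or a tensor product holds for most $n$. We use $\alpha_{M,n}$ to regard $G_{v_n}$ as a subgroup of $\mathrm{GL}(V)$.

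If $P$ is a subobject of a tensor construction on $M$, then $G_{v_n}$ stabilizes $\omega(P)$ for most $n$. By Chevalley's theorem, $\Gamma$ is the stabilizer of one such subspace, so $G_{v_n}\subset\Gamma$ for most $n$. Every $P\in\langle M\rangle$ is a subquotient of a tensor construction. Hence, for each $P$ and most $n$, the map $\alpha_{P,n}$ identifies the monodromy action on $\omega_{v_n}(P)$ with the action through $G_{v_n}\subset\Gamma$.

**Proposition 3.2:** *The group $G$ is normal in $\Gamma$, and $G^+\subset G_{v_n}\subset G$ for most $n$.*

*Proof:* Let $N$ be the normal subgroup of $\Gamma$ acting trivially on all constant objects of $\langle M\rangle$. By the descending chain condition, finitely many constant objects suffice to define it. So $G\subset N$, and $G_{v_n}\subset N$ for most $n$.

Let $P\in\langle M\rangle$. By Proposition 3.1, $\omega(P_0)$ is the space of coinvariants of $\omega(P)$ under $G$, and also under $G_{v_n}$ for most $n$. As $N$ acts trivially on $\omega(P_0)$, this is the space of $N$-coinvariants as well. By duality, the three groups have the same invariants in any given representation of $\Gamma$, for most $n$. Because $\Gamma/N$ is affine, every representation $W$ of $N$ embeds in a representation of $\Gamma$ [2]. Therefore, for each $W$,
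$$W^G=W^N,\qquad W^{G_{v_n}}=W^N\ \text{ for most }n.\tag{3.2.1}$$

Write $M=\Pi(A)$ with $A$ perverse and mixed. A composition series of $A$ gives a filtration of $M$. Let $M'$ be the associated graded object. The kernel of $N$ on $\omega(M')$ is unipotent and normal, so it lies in $N_u$. By Lemma 2.1, $G$ and most $G_{v_n}$ act semisimply on $\omega(M')$. Their images in $N/N_u$ are therefore reductive.

Proposition 1.2 now applies. The first equality in (3.2.1), used for all $W$, gives $G=N$. The second, used for the single representation provided by that proposition, gives $G_{v_n}\supset N^+$ for most $n$. ∎

## 4. Exponential tori and their torsion

From now on $M$ is the object $(*)$, so $G$ and $G_v$ are the groups of the introduction. It remains to find the image of $G_v$ in $G/G^+$.

**Lemma 4.1:** *The connection attached to any representation of $G/G^+$ becomes, over a finite extension of $\mathbb C(S)$, a direct sum of connections $e^h$ with $h$ in that extension.*

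*Proof:* Let $P\in\langle M\rangle$ correspond to a faithful representation of the toral group $\Gamma/\Gamma^+$. We first prove the assertion for $\Phi_\infty(P)$. Its Galois group is toral, so it is semisimple and it suffices to examine its constituents.

Fix $s\colon F\to\mathbb C$ as before. Taking Fourier transforms on this fibre is an exact tensor functor from $\mathcal P$ to connections on $\mathbb G_m$. So $\widehat{P_s}$ has toral Galois group, and it splits into connections of rank one after a substitution $t=u^m$. By (F), these have the form $u^ae^{cu^m}$. Their direct images are sums of connections $t^be^{ct}$, so all constituents of $\widehat{P_s}$ have rank one.

The Fourier transform preserves simplicity. By (F), each non-constant simple constituent of $P_s$ therefore has vanishing cycles of total dimension one. It is thus a skyscraper sheaf or a translate of a Kummer sheaf of rank one.

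Pass to a finite extension $F'$ of $F$ whose absolute Galois group fixes the isomorphism classes of these constituents. The Kummer characters have finite order, since they are Galois invariant and the cyclotomic character of $F'$ has open image. Enlarging $F'$, we may assume that the Kummer sheaves are defined over it. Each simple perverse constituent of $P$ over $F'$ is geometrically isotypic. Unless it is geometrically constant, it is therefore the translate by some $h\in F'$ of
$$\delta_0\otimes q^*\mathcal V\qquad\text{or}\qquad j_!\mathcal L[1]\otimes q^*\mathcal V,$$
where $\mathcal L$ is a non-trivial Kummer sheaf and $\mathcal V$ is lisse on a model of $F'$. In both cases its image under $\Phi_\infty$ is $e^h\otimes\mathcal V_\infty$.

It follows that the geometric monodromy group of $\mathcal V$ is toral. We claim that it is finite. On a finite cover, $\mathcal V$ is geometrically a sum of characters, and the arithmetic fundamental group preserves each isotypic part. Katz and Lang [10, Theorem 1] proved that, for a smooth geometrically connected variety over a finitely generated field of characteristic zero, the geometric fundamental group has finite image in the abelianized arithmetic one. Applied to the determinants of the isotypic parts, this proves the claim. The assertion for $\Phi_\infty(P)$ follows.

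By Proposition 3.2, $G$ is normal in $\Gamma$. The connected centre of $G^\circ/G_u$ is then a central torus of $\Gamma^\circ/\Gamma_u$, so the map $G^\circ/G^+\to\Gamma^\circ/\Gamma^+$ has finite kernel. The characters of $G^\circ/G^+$ occurring in $\omega(P)$ thus generate a subgroup of finite index in its character group. So, over a finite extension, the connection attached to any character has a tensor power, say the $m$th, of the form $e^h$. Over a further finite extension it is $e^{h/m}$. ∎

Apply the lemma to a faithful representation. We obtain a finite Galois extension of $\mathbb C(S)$, with group $Q$, and finitely many functions $h$ in it. In the complex vector space spanned by $1$ and their conjugates, choose a $Q$-stable complement to the constants. Adding a constant to $h$ does not change the connection $e^h$, so we may suppose that each $h$ lies in this complement. Let $\Lambda$ be the lattice generated by the functions $h$ and their conjugates.

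Enlarge $R$ inside $\mathbb C$ and shrink $S$. We may then assume that the extension comes from a finite étale $Q$-cover $S'\to S$ with geometrically connected fibres over $R$, and that $\Lambda\subset\mathcal O(S')$.

No non-zero element of $\Lambda$ is constant, so the exponentials of a basis of $\Lambda$ are algebraically independent over $\mathbb C(S')$. The field $\mathbb C(S')(e^h:h\in\Lambda)$ is therefore a Picard–Vessiot extension of $\mathbb C(S)$ with group
$$B=\operatorname{Hom}(\Lambda,\mathbb C^\times)\rtimes Q .$$
It contains the Picard–Vessiot extension belonging to $G/G^+$. Restriction gives a surjection
$$\beta\colon B\to G/G^+ .$$

For a finite place, let $\Lambda_k$ be the image of $\Lambda$ in $\mathcal O(S'_k)$. This is a finite-dimensional $\mathbb F_p$-vector space, and we define the finite subgroup
$$B_k=\operatorname{Hom}(\Lambda_k,\mathbb C^\times)\rtimes Q\subset B .$$

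A representation $W$ of $B$ has weight spaces $W_h$, $h\in\Lambda$. The sheaf $\bigoplus_hW_h\otimes\delta_h$ on $\mathbb A^1_{S'}$ is $Q$-equivariant, so it descends to $\mathbb A^1_S$. Let $\Xi(W)$ be the admissible object obtained by applying $\Pi$. As $\delta_h*\delta_{h'}=\delta_{h+h'}$, the functor $\Xi$ is an exact tensor functor.

**Lemma 4.2:** *The tensor functor $\Phi_\infty\Xi$ is the Picard–Vessiot correspondence for $B$. For almost all finite $v$, the tensor functor $\Phi_v\Xi$ is given by a surjection $\pi_1(S_v)\to B_k$.*

*Proof:* The object $\Phi_v\Xi(W)$ is the descent of $\bigoplus_hW_h\otimes h^*E_v$. This proves the first assertion.

For finite $v$, write $\psi(x)=\psi_0(\operatorname{Tr}_{k/\mathbb F_p}(cx))$ with $c\in k^\times$. Consider the cover of $S'_v$ parametrizing additive maps $y\colon\Lambda_k\to\mathbb G_a$ such that $y(h)^p-y(h)=ch$ for all $h$. It is a torsor over $S_v$ under $\operatorname{Hom}(\Lambda_k,\mathbb F_p)\rtimes Q$, which $\psi_0$ identifies with $B_k$. The sheaf that it associates to $W$ is $\Phi_v\Xi(W)$. We must show that the torsor is connected, that is, that $ch$ is not of the form $u^p-u$ in $\bar k(S')$ for any non-zero $h\in\Lambda_k$.

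Choose $h_1,\dots,h_m\in\Lambda$ forming a basis of $\mathbb C\Lambda$. After localizing $R$, we have $\Lambda\subset\sum Rh_j$, and $1,h_1,\dots,h_m$ are linearly independent on every geometric fibre. Every non-zero $h\in\Lambda_k$ is then non-constant.

Spread out a normal projective model of the generic fibre of $S'$, together with an effective Cartier divisor bounding the poles of the $h_j$. On almost all fibres, the pole orders of all elements of $\Lambda_k$ are then bounded by one constant. But a non-constant function $u^p-u$ has a pole of order at least $p$. This proves the lemma. ∎

All the ingredients of the main theorem are now in place.

**Theorem 4.3:** *For almost all finite places $v$, the sheaf $\mathcal F_v$ and the connection $\mathcal F_\infty$ have the same generic rank $r$, and $G_v$ is conjugate in $\mathrm{GL}_r(\mathbb C)$ to the inverse image of $\beta(B_k)$ under $G\to G/G^+$.*

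*Proof:* The ranks were compared in Section 2. Suppose that the assertion about groups fails at every term of a generic sequence $v_n$, with finite fields $k_n$.

Choose a faithful representation $W$ of $B$, and apply Section 3 to $\widetilde M=M\oplus\Xi(W)$. Denote the resulting groups by $\widetilde G$ and $\widetilde G_{v_n}$. The group $\widetilde G$ lies in the fibre product $G\times_{G/G^+}B$ and maps onto both factors. Unipotent elements lift under surjections, and $B$ has no non-trivial ones. Hence
$$\widetilde G^+=G^+\times1=\ker(\widetilde G\to B).$$
By Proposition 3.2, for most $n$ the group $\widetilde G_{v_n}$ is the inverse image in $\widetilde G$ of its image in $B$.

By Lemma 4.2, both $\omega\Xi$ and $\omega_{v_n}\Xi$ may be identified with the forgetful functor on representations of $B$, in such a way that monodromy at $v_n$ has image $B_{k_n}$. The isomorphism $\alpha$ then restricts to a tensor automorphism of the forgetful functor over $\Omega$. This is a point of $B(\Omega)$, so it is represented by a sequence $b_n\in B(\mathbb C)$. For most $n$, the map $\alpha_{\Xi(W),n}$ is the action of $b_n$. The image of $\widetilde G_{v_n}$ in $B$ is therefore $b_n^{-1}B_{k_n}b_n$.

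Lifting $b_n$ to $\widetilde G$, we see that $\widetilde G_{v_n}$ is conjugate to the inverse image of $B_{k_n}$. Projection to $G$ gives the asserted description of $G_{v_n}$ for most $n$, a contradiction. ∎

**Corollary 4.4:** *Over the original ring $R$, for almost all $v$, the group $G_v$ is conjugate to a subgroup of $G$ which has identity component $G^+$ and meets every component of $G$. If $G^\circ$ has no non-trivial character, in particular if it is semisimple, then $G_v$ is conjugate to $G$ for almost all $v$. Otherwise $p$ divides the number of components of $G_v$ for almost all $v$.*

*Proof:* Any dense open subset of the spectrum of the enlarged ring has image containing a dense open subset of $\operatorname{Spec}R$. So almost every place extends to one where Theorem 4.3 holds, after we replace $k$ by a finite extension and compose $\psi$ with the trace. This does not change $G_v$.

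The group $B_k$ is finite and meets every component of $B$, which gives the first two assertions. A non-trivial character of $G^\circ$ corresponds to a non-zero $h\in\Lambda$. Its image in $\Lambda_k$ is almost always non-zero, and then $\beta(B_k)$ contains an element of order $p$. ∎

## 5. Letting the characteristic grow

Larsen showed that a Sato–Tate measure which is a limit of measures of finite groups comes from a toral group [13, §4]. For exponential sums, we get a criterion in terms of the differential equation.

**Corollary 5.1:** *The following are equivalent:*

1. *$G_v$ is finite for a set of places whose image in $\operatorname{Spec}R$ is Zariski dense.*
2. *$G_v$ is finite for almost all $v$.*
3. *$G$ is toral.*
4. *$\mathcal F_\infty$ has a basis of solutions of the form $e^hu$, where $h$ is an algebraic function and $u$ is a vector of algebraic functions.*

*Proof:* By Corollary 4.4, each of the first three conditions says that $G^+=1$. Lemma 4.1 shows that (3) implies (4). Under (4), the connection is a sum of rank one connections over a finite extension, so $G^\circ$ is a torus. ∎

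Although the torus is absent from each $G_v$, it reappears in the limiting distribution of the sums.

**Theorem 5.2:** *Let $v_n$ be a generic sequence of places. Suppose that for each $n$, some constant twist $\mathcal F_n$ of $\mathcal F_{v_n}$ is lisse and pure of weight zero on $S_{k_n}$, and has equal arithmetic and geometric monodromy groups. Then $G$ is reductive. As $n\to\infty$, the traces of Frobenius on $\mathcal F_n$ at the points of $S(k_n)$ become equidistributed for the direct image, under the trace on $V$, of Haar measure on a maximal compact subgroup of $G$.*

*Proof:* Purity makes $G_{v_n}$ reductive. By Corollary 4.4, $G^+$ is reductive, and hence so is $G$.

The traces have absolute value at most $r$, so it suffices to prove convergence of moments. Fix $a,b\ge0$, and put $P=M^{*a}*(M^\vee)^{*b}$. For a suitable $U$ and all large $n$, we have
$$\Phi_{v_n}(P)\cong\mathcal F_n^{\otimes a}\otimes(\mathcal F_n^\vee)^{\otimes b}$$
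on $U_{v_n}$. By (3.1.1), the compactly supported Betti numbers of this sheaf are the same for all large $n$, and the top one is $\dim(V^{\otimes a}\otimes V^{*\otimes b})^G$.

Since the arithmetic and geometric groups agree, Frobenius acts on the top cohomology by $|k_n|^d$. On the remaining cohomology its eigenvalues have absolute value at most $|k_n|^{d-1/2}$ [3, 3.3.1]. Write $t_n(s)$ for the trace at $s$. The trace formula, with the Lang–Weil estimates for $S$ and $U$, gives
$$\frac1{|S(k_n)|}\sum_{s\in S(k_n)}t_n(s)^a\,\overline{t_n(s)}^{\,b}=\dim(V^{\otimes a}\otimes V^{*\otimes b})^G+O_{a,b}(|k_n|^{-1/2}).$$
The main term is the corresponding moment of the stated measure. ∎

Two limitations remain. The proof gives no explicit bound for the excluded primes. Also, the complex $\mathcal K$ is fixed throughout, so we claim no uniformity for multiplicative characters whose order grows with $p$.
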